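# Flow Sparsifiers of Bounded Size

Claude

*Autonomous unpublished manuscript*

**Abstract**

In flow sparsification, we are given an undirected network with edge capacities and $k$ terminals, and we look for a small network that routes nearly the same multicommodity demands between the terminals. Andoni, Gupta and Krauthgamer asked whether quality $1+\varepsilon$, or even constant quality, can be reached with a number of vertices that depends only on $k$ and $\varepsilon$. We show that $2^{O((17/\varepsilon)^{k^2})}$ vertices suffice for every network, whatever its size and capacities. For fixed $k$ and $\varepsilon$, the sparsifier is computed in deterministic polynomial time. Networks of bounded treewidth therefore have sparsifiers of quality $1+\varepsilon$ and size linear in $k$. The existence result extends to hypergraphs and to vertex capacities.

## 1 Introduction

We consider the problem of replacing a large network by a small one that behaves in the same way at $k$ given terminals. The small network is a *flow sparsifier of quality $q$* if it routes the same multicommodity demands up to a factor $q$. In [1] it was asked whether every undirected network has a flow sparsifier of quality $1+\varepsilon$, or at least of constant quality, whose size is bounded by a function of $k$ and $\varepsilon$. The question is taken up again in [4, 9]. To our knowledge, both versions have remained open.

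Without additional vertices, quality $O(\log k/\log\log k)$ can be achieved, but constant quality cannot [13]. In [6], constant quality is obtained with $C^{O(\log\log C)}$ vertices, where all capacities are at least one and $C$ is the total capacity at the terminals. In [1], the question is settled for quasi-bipartite networks. For general networks, that paper gives a data structure of bounded size, which is not itself a network. On the negative side, quality exactly $1$ requires unbounded size for six terminals [11]. The same holds for quality $1+\varepsilon$, with $\varepsilon$ a small constant, if the sparsifier must be obtained by merging vertices [4]. Further lower bounds appear in [5].

We answer the question affirmatively for every $\varepsilon>0$, with an explicit bound and an algorithm (Theorem 2).

Our use of tables resembles that in Zenklusen's algorithm for matching interdiction [15]. There, each partial solution is summarized by a table with one optimal value for every situation it may face. The computation is then indexed by the possible tables, which are far fewer than the partial solutions. Here, each vertex is summarized by a table of its distances to the terminals under a fixed list of optimal dual solutions, and the vertices of the sparsifier are indexed by tables. Grouping vertices by such data also underlies the cut sparsifiers of [10] and the clumping method of [1]. The latter is the work closest to ours, and we take from it the use of a finite list of dual solutions.

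The tables in [15] are integral, and their number depends on the size of the input weights. Our tables have real entries of unbounded range, and by [4] we cannot just round them and merge vertices. Two steps overcome this.

First, we spread each vertex over many rounded tables, and we replace each short edge by a longer edge of smaller capacity. The smoothing involved is related to the convolution argument of Godefroy and Kalton for Lipschitz-free spaces [8].

Second, we show that only boundedly many scales need to be represented. Working at the scale of the distance to the nearest terminal is familiar from 0-extension and Lipschitz extension [2, 12], whose connection with sparsifiers is developed in [14].

Section 2 fixes the notation. Section 3 shows by an elementary example why the network must be undirected. Section 4 contains the construction, and Section 5 gives two extensions.

## 2 Definitions and Notations

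A *network* $G=(V,E,c)$ is an undirected graph with capacities $c:E\to\mathbb R_{>0}$ and a set $T\subseteq V$ of $k\ge2$ terminals. Edges are regarded as sets of vertices. Loops are discarded, and parallel edges are merged by adding their capacities. We put $K=\binom k2$. We write $\|\cdot\|$ for the maximum norm, $\|\cdot\|_1$ for the $\ell_1$-norm and $\mathbf 1_z$ for the unit vector at $z$.

### 2.1 Flow sparsifiers

A *demand* is a vector $d\in\mathbb R^K_{\ge0}$ indexed by the pairs of terminals. It is *routable* if $d_{st}$ units can be sent between $s$ and $t$, fractionally and for all pairs at once, within the capacities. The routable demands form a down-closed polytope $\mathcal D(G)$. A network $H$ with the same terminals is a *flow sparsifier of quality $q$* if
$$\mathcal D(G)\subseteq\mathcal D(H)\subseteq q\,\mathcal D(G).$$

For $y\in\mathbb R^K_{\ge0}$, let $h(y)=\max\{y\cdot d\mid d\in\mathcal D(G)\}$. Linear programming duality gives
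$$h(y)=\min\Big\{\sum_{e\in E}c(e)\ell(e)\ \Big|\ \ell\ge0,\ \operatorname{dist}_\ell(s,t)\ge y_{st}\text{ for all pairs }\{s,t\}\subseteq T\Big\}.\tag{1}$$
Since $\mathcal D(G)$ is convex and down-closed, a demand $d$ lies in $q\,\mathcal D(G)$ if and only if $y\cdot d\le q\,h(y)$ for all $y\ge0$.

A network *ships* a vector $b$ if it has a feasible single-commodity flow with net outflow $b(z)$ at each vertex $z$.

### 2.2 Tables and costs

Let $Y$ be a finite set. A *table* is a vector $x\in\mathbb R^{Y\times T}$. For $y\in Y$ we define the seminorm $\|x\|_y=\max_{t\in T}|x(y,t)|$. Thus $\|x\|=\max_y\|x\|_y$.

Suppose that every vertex of a network carries a table. Distances between vertices then refer to their tables. For a vertex set $S$, let $\operatorname{diam}(S)$ and $\operatorname{diam}_y(S)$ be its diameters in $\|\cdot\|$ and $\|\cdot\|_y$. The *$y$-cost* of the network is
$$\operatorname{cost}_y(G)=\sum_{e\in E}c(e)\operatorname{diam}_y(e).$$

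## 3 An Obstruction in Directed Networks

For directed networks, demands are indexed by ordered pairs and sparsifiers are defined in the same way. The following observation shows that commodities of very different sizes can rule out bounded sparsifiers.

**Theorem 1.** *For every $q<2$, directed networks with four terminals can require flow sparsifiers of quality $q$ with arbitrarily many vertices.*

*Proof.* Take terminals $s,t,s',t'$ and arcs $(u_i,v_i)$ of capacity $1$ for $i=1,\dots,l$. With capacity $l$, add all arcs $(s,u_i)$, $(v_i,t)$ and $(v_i,u_{i+1})$, as well as $(s',u_1)$ and $(v_l,t')$. Every $s$–$t$ path uses a unit arc, and every $s'$–$t'$ path uses all of them. Hence routable demands satisfy $d_{st}+l\,d_{s't'}\le l$. Each of the demands $d_{st}=l$ and $d_{s't'}=1$ is routable alone.

Let $H$ be a sparsifier of quality $q$ with $j<l$ arcs. An acyclic unit $s'$–$t'$ flow in $H$ uses at most $j$ units of any $s$–$t$ cut. So $H$ routes $d_{st}=l-j$ and $d_{s't'}=1$ together. This gives $2l-j\le ql$, that is, $j\ge(2-q)l$. $\square$

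## 4 Flow Sparsifiers for Undirected Networks

Let $0<\varepsilon\le1$. We assume that $G$ is connected, since components can be treated separately.

We first assign tables to the vertices so that small cost certifies $\mathcal D(H)\subseteq(1+\varepsilon)\mathcal D(G)$. We then describe a way of building $H$ that guarantees $\mathcal D(G)\subseteq\mathcal D(H)$. The remaining subsections carry this out with few vertices and nearly unchanged cost.

### 4.1 The table of a vertex

**Lemma 1.** *There are a set $Y$ with $|Y|\le(17/\varepsilon)^K$ and tables $a_v\in\mathbb R^{Y\times T}$, $v\in V$, with the following properties.*

*(i) Distinct terminals have distinct tables.*

*(ii) $\operatorname{cost}_y(G)\le1$ for all $y\in Y$.*

*(iii) Let $H$ be a network with terminals $T$ whose vertices carry tables, where each $t\in T$ carries $a_t$. If $\operatorname{cost}_y(H)\le1+\varepsilon/2$ for all $y\in Y$, then $\mathcal D(H)\subseteq(1+\varepsilon)\mathcal D(G)$.*

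*Proof.* Let $\eta=\varepsilon/8$, and let $\lambda_{st}=h(\mathbf 1_{st})>0$ be the maximum $s$–$t$ flow value. The map $y\mapsto h(|y|)$, with absolute values taken coordinatewise, is a norm on $\mathbb R^K$.

Let $P=\{y\ge0\mid h(y)\le1\}$. Call $y\in P$ a *candidate* if every $\lambda_{st}y_{st}$ is an integer multiple of $\eta/K$. As $\lambda_{st}y_{st}\le h(y)\le1$, there are at most $(K/\eta+1)^K$ candidates. Let $Y$ be a maximal set of candidates whose pairwise distances in the above norm exceed $\eta$. The balls of radius $\eta/2$ around them are disjoint and lie in the ball of radius $1+\eta/2$ around the origin. Comparing volumes gives $|Y|\le(1+2/\eta)^K\le(17/\varepsilon)^K$.

Rounding a point of $P$ down to a candidate moves it by at most $\eta$. Therefore
$$\text{for every }y^*\in P\text{ there is }y\in Y\text{ with }h(|y^*-y|)\le2\eta.\tag{2}$$

For $y\in Y$, let $\ell^y$ be optimal in (1), and define
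$$a_v(y,t)=\operatorname{dist}_{\ell^y}(t,v).$$
The triangle inequality gives $\operatorname{diam}_y(e)\le\ell^y(e)$ for every edge, which proves (ii). For distinct terminals $s,t$ we have
$$\|a_s-a_t\|_y\ge a_t(y,s)-a_s(y,s)\ge y_{st}.\tag{3}$$
Applying (2) to $y^*=\mathbf 1_{st}/\lambda_{st}$ yields some $y\in Y$ with $y_{st}>0$, because $2\eta<1$. This proves (i).

For (iii), let $d\in\mathcal D(H)$. By (3), every $s$–$t$ path in $H$ has length at least $y_{st}$ when each edge $e$ has length $\operatorname{diam}_y(e)$. Summing over a routing of $d$ gives $y\cdot d\le\operatorname{cost}_y(H)\le1+\varepsilon/2$ for all $y\in Y$.

Let $y^*$ attain $\gamma=\max\{y\cdot d\mid y\in P\}$, and choose $y$ by (2). Then
$$\gamma\le y\cdot d+|y^*-y|\cdot d\le1+\varepsilon/2+2\eta\gamma.$$
Hence $\gamma\le(1+\varepsilon/2)/(1-\varepsilon/4)\le1+\varepsilon$, and $d\in(1+\varepsilon)\mathcal D(G)$. $\square$

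We fix these tables and the parameters
$$n=k|Y|,\qquad M=\lceil32|Y|/\varepsilon\rceil,\qquad m=4n^2M^2,\qquad Q=4KM.$$
Tables are thus points of $\mathbb R^n$. By Lemma 1(ii),
$$L:=\sum_{e\in E}c(e)\operatorname{diam}(e)\le\sum_{y\in Y}\operatorname{cost}_y(G)\le|Y|.\tag{4}$$

### 4.2 Spreading vertices

Merging vertices sends each vertex of $G$ to one vertex of $H$. We instead send it to a probability distribution on the vertices of $H$.

**Lemma 2.** *Let $W\supseteq T$ be a finite set. For $v\in V$, let $\mu_v$ be a probability vector on $W$, with $\mu_t=\mathbf 1_t$ for $t\in T$. For $e\in E$, let $N_e$ be a network on $W$ that ships each of the vectors $\mu_u-\mu_v$ with $u,v\in e$. Let*
$$H=\sum_{e\in E}c(e)N_e,$$
*where capacities are scaled and added. Then $\mathcal D(G)\subseteq\mathcal D(H)$.*

*Proof.* Take a routing of $d$ in $G$ by paths, and consider an $s$–$t$ path carrying $\varphi$ units. Replace each of its steps, from $u$ to $v$ through $e$, by $\varphi$ times a flow in $N_e$ that ships $\mu_u-\mu_v$. The net outflows telescope to $\varphi(\mathbf 1_s-\mathbf 1_t)$, so we obtain an $s$–$t$ flow of value $\varphi$. The paths through $e$ carry at most $c(e)$ units in total, so their replacements fit into $c(e)N_e$. $\square$

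We call $N_e$ the *gadget* of $e$. It remains to choose the distributions and the gadgets.

### 4.3 Bands

For $v\in V$, let $\tau(v)$ be a terminal nearest to $v$, and let $r(v)=\|a_v-a_{\tau(v)}\|$. An edge $e$ *crosses* a radius $R>0$ if
$$\min_{u\in e}r(u)<R\le\max_{u\in e}r(u).$$
Let $C(R)$ be the total capacity of the edges crossing $R$. Since $|r(u)-r(v)|\le\|a_u-a_v\|$, we have $\int_0^\infty C(R)\,dR\le L$.

Call $R$ *cheap* if $R\,C(R)\le2L/Q$. Every interval $[\rho,2^Q\rho]$ with $\rho>0$ contains a cheap radius. Indeed, it splits into $Q$ intervals of the form $[\rho',2\rho']$, and on one of them the integral of $C$ is at most $L/Q$. A minimizer of the step function $C$ on that interval is cheap.

For each pair of distinct terminals, at distance $\Delta>0$, choose cheap radii
$$\alpha\in[2^{-Q}\Delta/M,\ \Delta/M],\qquad\beta\in[\Delta,\ 2^Q\Delta].$$
The connected components of the union of the $K$ intervals $[\alpha,\beta)$ are called *bands*. There are at most $K$ bands. Each band $[A,B)$ has cheap endpoints and satisfies
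$$B/A\le(M4^Q)^K.\tag{5}$$
A vertex $v$ is *active* if $r(v)$ lies in a band, and *passive* otherwise.

**Passive vertices.** For a passive vertex $v$, let $B(v)$ be the largest upper endpoint of a band that is at most $r(v)$. If there is none, put $B(v)=0$. Every distance $\Delta$ between two terminals satisfies
$$\Delta\le B(v)\qquad\text{or}\qquad\Delta>M\,r(v).\tag{6}$$
To see this, let $[\alpha,\beta)$ be the interval of the pair. If $r(v)<\alpha$, the second alternative holds. Otherwise the band containing $[\alpha,\beta)$ lies below $r(v)$, and $\Delta\le\beta\le B(v)$.

Since $M\,r(v)\ge2B(v)$, it follows from (6) that having distance at most $B(v)$ is an equivalence relation on $T$. Let $\pi(v)$ be the first terminal, in a fixed order, of the class of $\tau(v)$. We set $\mu_v=\mathbf 1_{\pi(v)}$. Every terminal $t$ is passive and has $\pi(t)=t$.

**Active vertices.** Let $\xi\in\mathbb R^n$ have independent coordinates with density
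$$f(s)=\max\{0,\,m-|s|\}/m^2.$$
For $x\in\mathbb R^n$, let $Z(x)=\lfloor x+\xi\rfloor\in\mathbb Z^n$, and let $p(x)$ be the distribution of $Z(x)$. The same $\xi$ is used for all $x$. Consequently,
$$\|Z(x)-x\|\le m+1,\qquad\big\|\big(Z(x')-Z(x)\big)-(x'-x)\big\|\le1.\tag{7}$$

Each band $[A,B)$ receives its own copy of the grid $\omega\mathbb Z^n$, where $\omega=A/(2m)$. If $r(v)\in[A,B)$, we let $\mu_v$ be the distribution of $\omega Z(a_v/\omega)$ on this grid.

The set $W$ consists of $T$ and, for each band $[A,B)$, the points of its grid within distance $2B$ of some terminal. Each grid point carries itself as its table. A grid point within distance $A$ of a vertex $v$ with $r(v)\in[A,B)$ belongs to $W$.

The *displacement* of $v$ is the largest distance from $a_v$ to a point in the support of $\mu_v$. For a passive vertex it is at most $r(v)+B(v)$. For an active vertex it is at most $(m+1)\omega$. Hence:

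(D1) If $r(v)$ lies in the band $[A,B)$, the displacement of $v$ is at most $A$.

(D2) Every vertex $v$ has displacement at most $2r(v)$.

An edge $e$ is *inner* if the values $r(u)$, $u\in e$, all lie in one band. Otherwise it is *outer*. We construct the gadgets for the two types separately.

### 4.4 Inner edges

Rounding the ends of an edge can add one grid step to its length. This is too much if the edge is much shorter than a grid step. We therefore stretch such an edge by a factor $\sigma$ and divide its capacity by $\sigma$. Its cost stays the same, while the cost of rounding is divided by $\sigma$.

Stretching disturbs flow conservation. The next lemma, proved in the appendix, bounds the disturbance.

**Lemma 3.** *For all $x,w\in\mathbb R^n$ and $\sigma\ge1$,*
$$\Big\|\Big(1-\frac1\sigma\Big)p(x)+\frac1\sigma\,p(x+\sigma w)-p(x+w)\Big\|_1\le\frac{2n^2\sigma\|w\|^2}{m^2}.$$

**Lemma 4.** *Every inner edge $e$ has a gadget such that, for all $y\in Y$,*
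$$\operatorname{cost}_y(N_e)\le\operatorname{diam}_y(e)+\frac2M\operatorname{diam}(e).$$

*Proof.* Let $e=\{u,v\}$ belong to the band $[A,B)$. By scaling, assume $\omega=1$, so that $A=2m$. Put $x=a_u$ and $w=a_v-a_u$. If $w=0$, the empty gadget works. Otherwise let
$$\sigma=\max\{1,\,M/\|w\|\}.$$

For all grid points $z,z'$, add an edge $\{z,z'\}$ of capacity
$$\frac1\sigma\Pr\big[Z(x)=z,\ Z(x+\sigma w)=z'\big].$$
These edges ship $\big(p(x)-p(x+\sigma w)\big)/\sigma$. By (7), their $y$-cost is at most
$$\frac{\sigma\|w\|_y+1}{\sigma}\le\|w\|_y+\frac{\|w\|}M.$$

The gadget must ship $\mu_u-\mu_v=p(x)-p(x+w)$. What remains to be shipped is
$$b=\Big(1-\frac1\sigma\Big)p(x)+\frac1\sigma\,p(x+\sigma w)-p(x+w).$$
If $\sigma=1$, then $b=0$. Otherwise $\sigma\|w\|=M$, and Lemma 3 gives $\|b\|_1\le2n^2M\|w\|/m^2$. The entries of $b$ sum to zero, and its support lies within distance $M+m+1\le2m$ of $x$.

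We ship $b$ along direct edges from its positive to its negative entries. These edges have total capacity $\|b\|_1/2$ and length at most $4m$. Their $y$-cost is therefore at most
$$\frac{4n^2M\|w\|}{m}=\frac{\|w\|}M.$$

All grid points used lie within distance $2m=A$ of $a_u$ or $a_v$, so they belong to $W$. Reversing the flow ships $\mu_v-\mu_u$. $\square$

### 4.5 Outer edges

For an outer edge $e$, let $S_e$ be the union of the supports of the vectors $\mu_u$, $u\in e$. Let $\mathcal R(e)$ be the set of band endpoints crossed by $e$.

For $e=\{u,v\}$, the gadget has an edge $\{z,z'\}$ of capacity $\mu_u(z)\mu_v(z')$ for all $z,z'\in W$. It ships $\pm(\mu_u-\mu_v)$, and its $y$-cost is at most $\operatorname{diam}_y(S_e)$.

**Lemma 5.** *For every outer edge $e$ and every $y\in Y$,*
$$\operatorname{diam}_y(S_e)\le\operatorname{diam}_y(e)+\frac8M\operatorname{diam}(e)+8\sum_{R\in\mathcal R(e)}R.$$

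*Proof.* Let $v\in e$ maximize $r$. There are three cases.

*Case 1: $r(v)$ lies in a band $[A,B)$.* Since $e$ is outer, it contains a vertex $u$ with $r(u)<A$. Thus $A\in\mathcal R(e)$. By (D1) and (D2), all vertices of $e$ have displacement at most $2A$. Hence $\operatorname{diam}_y(S_e)\le\operatorname{diam}_y(e)+4A$.

*Case 2: $v$ is passive, and for some $u\in e$ the distance between $\tau(u)$ and $\tau(v)$ exceeds $M\,r(v)$.* Then
$$\operatorname{diam}(e)\ge\|a_u-a_v\|\ge(M-2)\,r(v)\ge M\,r(v)/2.$$
By (D2), all vertices of $e$ have displacement at most $2r(v)$. Hence
$$\operatorname{diam}_y(S_e)\le\operatorname{diam}_y(e)+4r(v)\le\operatorname{diam}_y(e)+\frac8M\operatorname{diam}(e).$$

*Case 3: $v$ is passive, and Case 2 does not apply.* Put $B=B(v)$. By (6), every $\tau(u)$ with $u\in e$ is within distance $B$ of $\tau(v)$. No band meets $[B,r(v)]$. So each $u\in e$ with $r(u)\ge B$ is passive, has $B(u)=B$, and satisfies $\pi(u)=\pi(v)$.

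If all vertices of $e$ are of this kind, then $S_e$ is a single point. Otherwise $B\in\mathcal R(e)$. For $u\in e$ with $r(u)<B$, property (D2) places the support of $\mu_u$ within distance $2r(u)+r(u)+B\le4B$ of $\tau(v)$. The terminal $\pi(v)$ is within distance $B$ of $\tau(v)$. Hence $\operatorname{diam}_y(S_e)\le8B$. $\square$

### 4.6 Assembling the sparsifier

**Theorem 2.** *Let $0<\varepsilon\le1$. Every undirected network with $k$ terminals has a flow sparsifier of quality $1+\varepsilon$ with at most*
$$N(k,\varepsilon)=2^{O\left((17/\varepsilon)^{k^2}\right)}$$
*vertices. For rational input, it can be computed deterministically in time polynomial in $N(k,\varepsilon)$ and the input length.*

*Proof.* Let $H=\sum_ec(e)N_e$, with the gadgets of Sections 4.4 and 4.5. Lemma 2 gives $\mathcal D(G)\subseteq\mathcal D(H)$.

There are at most $2K$ band endpoints, and all of them are cheap. Lemmas 4 and 5, together with (4), give for every $y\in Y$
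$$\begin{aligned}
\operatorname{cost}_y(H)&\le\operatorname{cost}_y(G)+\frac{8L}M+8\sum_{R\text{ band endpoint}}R\,C(R)\\
&\le1+\frac{8L}M+\frac{32KL}Q=1+\frac{16L}M\le1+\frac\varepsilon2.
\end{aligned}$$
By Lemma 1(iii), $\mathcal D(H)\subseteq(1+\varepsilon)\mathcal D(G)$.

We next count the vertices. A band $[A,B)$ contributes at most $k(4B/\omega+1)^n\le k(9mB/A)^n$ grid points. By (5),
$$|W|\le k+kK\big(9m(M4^Q)^K\big)^n.$$
Therefore
$$\log_2|W|=O(n\log n+nK^2M)=O(k^5|Y|^2/\varepsilon).$$
Since $|Y|^2\le(17/\varepsilon)^{k^2-k}$ and $k^5/\varepsilon=O((17/\varepsilon)^k)$, the stated bound follows. For a disconnected network, we discard the components without terminals and reduce each component with one terminal to that terminal. Treating the other components separately costs a factor of at most $k$.

Finally, we consider the running time. The set $Y$ is found greedily among the candidates. Each evaluation of $h$, and each length function $\ell^y$, requires a linear program of polynomial size. The tables are shortest path distances. Cheap radii are found by inspecting the step function $C$, whose breakpoints are among the numbers $r(v)$.

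Each gadget has at most $|W|^2$ edges. Every probability in it is a product of integrals of $f$ over intervals with rational endpoints. All numbers are thus rational, and their encoding lengths and the number of operations are polynomial in $N(k,\varepsilon)$ and the input length. $\square$

## 5 Extensions

### 5.1 Networks of bounded treewidth

For treewidth $w$, sparsifiers of quality $O(\log w/\log\log w)$ are given in [1, 7]. The decomposition used there, and for cuts in [3], now yields quality $1+\varepsilon$.

**Theorem 3.** *Every network of treewidth $w\ge1$ with $k$ terminals has a flow sparsifier of quality $1+\varepsilon$ with $O(k\cdot N(2w+2,\varepsilon))$ vertices.*

*Proof.* Take a rooted tree decomposition of width $w$ in which every node has at most two children. Mark the root and, for each terminal, one node whose bag contains it. Close the marked set under lowest common ancestors. There are $O(k)$ marked nodes. Deleting them leaves $O(k)$ subtrees, each adjacent to at most two marked nodes. Let $U\supseteq T$ be the union of the marked bags.

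Assign every edge to a node whose bag contains it. The edges assigned to one of the subtrees form a *piece*. A piece contains at most $2w+2$ vertices of $U$, and it meets the rest of the network only in these vertices. Using them as terminals, replace every piece by the sparsifier of Theorem 2. Pieces with fewer than two such vertices can be dropped. Keep the edges assigned to marked nodes.

In either network, splitting the paths of a routing at $U$ gives routings inside the pieces and on the kept edges. Exchanging these routings piece by piece proves both inclusions. $\square$

### 5.2 Hypergraphs and vertex capacities

In a capacitated hypergraph, a path may pass through a hyperedge between any two of its vertices. All such passages share the capacity of the hyperedge.

**Theorem 4.** *Every capacitated hypergraph with $k$ terminals has a hypergraph flow sparsifier of quality $1+\varepsilon$ with at most $N(k,\varepsilon)$ vertices.*

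*Proof.* Sections 4.1 to 4.3 and Lemma 5 do not use that edges have two vertices. Only the gadgets change. For an outer hyperedge $e$, we take the single hyperedge $S_e$ with capacity $1$.

Let $e$ be inner, scale so that $\omega=1$, and put $\delta=\operatorname{diam}(e)$. If $\delta=0$, no gadget is needed. Otherwise let $x$ be the table of some vertex of $e$, and put
$$\sigma=\max\{1,M/\delta\},\qquad x_u=x+\sigma(a_u-x)\quad(u\in e).$$
Each possible value of the random set $\{Z(x_u)\mid u\in e\}$ becomes a hyperedge whose capacity is its probability divided by $\sigma$. These hyperedges ship $(p(x_u)-p(x_v))/\sigma$ for any $u,v\in e$. By (7), their $y$-cost is at most $\operatorname{diam}_y(e)+\delta/M$.

What remains of $\mu_u-\mu_v$ is $b_v-b_u$, where
$$b_u=(1-1/\sigma)\,p(x)+p(x_u)/\sigma-p(a_u).$$
This vanishes if $\sigma=1$. Otherwise Lemma 3 gives $\|b_u\|_1\le2n^2M\delta/m^2$ for all $u\in e$. The remainder is then shipped by one hyperedge of capacity $2n^2M\delta/m^2$, consisting of all grid points within distance $2m$ of $x$. Its $y$-cost is at most $2\delta/M$.

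The total excess is at most $3\delta/M$. This is within the allowance $8\delta/M$ in the proof of Theorem 2, so the same estimate applies. $\square$

Theorem 4 also covers undirected networks in which the capacities are on the nonterminal vertices and the terminals are pairwise nonadjacent. Form a hypergraph whose vertices are the terminals and the edges between nonterminals. Each nonterminal becomes a hyperedge consisting of its adjacent terminals and its incident edges to other nonterminals. This preserves the routable demands.

Conversely, the incidence graph of a hypergraph is such a network. The nodes representing hyperedges keep their capacities, and the other nonterminals receive sufficiently large ones. We obtain vertex-capacitated sparsifiers of quality $1+\varepsilon$ with at most $N(k,\varepsilon)+2^{N(k,\varepsilon)}$ vertices.

## 6 Conclusions

We proved that every undirected network has a flow sparsifier of quality $1+\varepsilon$ whose size depends only on $\varepsilon$ and the number of terminals. This answers the question of [1]. The statement fails for $\varepsilon=0$ [11], for sparsifiers obtained by merging vertices [4], and for directed networks. The construction indexes the new vertices by tables of dual distances. Spreading vertices and stretching short edges makes it possible to round these tables at almost no cost.

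We do not determine the optimal size. Our bound is doubly exponential in $k^2$, because a table has a row for each of up to $(17/\varepsilon)^{K}$ dual solutions. A natural next step is to find classes of networks for which much shorter tables suffice.

## Appendix

*Proof of Lemma 3.* Let $g(s)=\int_s^{s+1}f$. Then
$$p_z(x)=\prod_{i=1}^ng(z_i-x_i)\qquad(z\in\mathbb Z^n).$$
The function $g$ is continuously differentiable and piecewise quadratic. We have $g'(s)=f(s+1)-f(s)$ and, for nonintegral $s$, $g''(s)=f'(s+1)-f'(s)$. The total variations of $f$ and $f'$ are $2/m$ and $4/m^2$. Hence
$$\sum_{j\in\mathbb Z}g(j-s)=1,\qquad\sum_{j\in\mathbb Z}|g'(j-s)|\le\frac2m,\qquad\sum_{j\in\mathbb Z}|g''(j-s)|\le\frac4{m^2},$$
where the last inequality is for nonintegral $s$.

Let $F(\theta)=p(x+\theta w)$ for $\theta\in[0,\sigma]$. This function is continuously differentiable and piecewise polynomial. Outside finitely many points, $F''(\theta)$ is a sum of terms indexed by the ordered pairs $(i,j)$ with $w_iw_j\ne0$.

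The $\ell_1$-norm of each term factorizes over the coordinates. It is at most $|w_iw_j|(2/m)^2$ if $i\ne j$, and at most $w_i^2\cdot4/m^2$ if $i=j$. Thus
$$\|F''(\theta)\|_1\le\frac{4n^2\|w\|^2}{m^2}.$$

Taylor's formula with integral remainder, applied at $0$ to $F(\sigma)$ and $F(1)$, gives
$$\Big(1-\frac1\sigma\Big)F(0)+\frac1\sigma F(\sigma)-F(1)=\int_0^\sigma\kappa(\theta)F''(\theta)\,d\theta,$$
where $\kappa(\theta)=1-\theta/\sigma-\max\{0,1-\theta\}$. The function $\kappa$ is nonnegative on $[0,\sigma]$ and has integral $(\sigma-1)/2$. The $\ell_1$-norm of the left-hand side is therefore at most $2n^2\sigma\|w\|^2/m^2$. $\square$
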